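# A global tame Birkhoff map for the defocusing Davey–Stewartson II equation on the two-dimensional torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct Birkhoff coordinates for the defocusing Davey–Stewartson II equation on an arbitrary flat two-torus, on the whole of the scaling critical space $L^2$. The Birkhoff map is a canonical, norm preserving, real analytic diffeomorphism onto $\ell^2$. The map and its inverse satisfy tame estimates in every Sobolev space, for data of any size, and they are tame majorant analytic near the origin. The actions are the areas of the real ovals of the Fermi curve of the Dirac operator. The proof rests on a global Vey type theorem in infinite dimensions.

## 1. Introduction and statement of the main result

### 1.1 Introduction

Let $\mathbb T^2=\mathbb R^2/\Gamma$, where $\Gamma$ is any lattice. The defocusing Davey–Stewartson II equation (DS-II) is

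$$
i\dot u=-(\partial_1^2-\partial_2^2)u+2u\,\mathcal R(|u|^2),\qquad \mathcal R:=(\partial_1^2-\partial_2^2)\Delta^{-1},\quad \mathcal R1:=0. \tag{1.1}
$$

It is an integrable extension to two space dimensions of the defocusing cubic Schrödinger equation (dNLS). On functions of $x_1$ alone it reduces to dNLS, up to a time dependent phase.

On the circle, the integrability of dNLS is expressed by the Birkhoff map of Grébert and Kappeler [GK]. This is a global canonical change of variables which turns the equation into a family of rotations. Maspero [Ma] proved that near the origin a Birkhoff map can be chosen tame majorant analytic, which is the property needed in normal form arguments. His motivation was the study of one-dimensional tori inside a Schrödinger equation on $\mathbb T^2$ [MP].

Here we construct a Birkhoff map for the two-dimensional equation (1.1), with no smallness assumption. There are three obstacles. The Lax operator is a partial differential operator, so there is no monodromy matrix. The energy is indefinite. Finally, the mass, which is the obvious coercive invariant, is scaling critical.

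### 1.2 Main result

Integrals over $\mathbb T^2$ are taken with respect to the normalized measure. Let $\Lambda$ be the dual lattice, regarded as a subset of $\mathbb C$ through $k=k_1+ik_2$, and let $e_k(x)=e^{ik\cdot x}$. For $u=\sum_k\xi_ke_k$ put

$$\|u\|_s^2=\sum_k(1+|k|)^{2s}|\xi_k|^2,\qquad \|u\|=\|u\|_0 .$$

The Fourier transform identifies $H^s$ with a sequence space $h^s$, and $L^2$ with $\ell^2$. We denote it by $\mathbb 1$. The symplectic form is $\omega(u,v)=2\operatorname{Im}\int\bar uv$, so the Hamiltonian vector field $X_F$ is given by $i\dot\xi_k=\partial F/\partial\bar\xi_k$. The Hamiltonian of (1.1) is

$$
H(u)=\operatorname{Re}\Big(\sum_k k^2|\xi_k|^2+\sum_{l\ne0}\frac{l}{\bar l}\,\big|\widehat{|u|^2}(l)\big|^2\Big),\qquad u\in H^1 .
$$

The complexification $H^s_c$ consists of pairs $\zeta=(u,\tilde u)$, with $\tilde u=\sum\eta_ke_{-k}$ and $\|\zeta\|_s^2=\frac12(\|u\|_s^2+\|\tilde u\|_s^2)$. A pair is *real* if $\tilde u=\bar u$. Let $\mathcal U(R,\delta)\subset L^2_c$ be the open $\delta$-neighborhood of the real ball $\{\|u\|\le R\}$. We call a map on $L^2$ *uniformly analytic* if, for every $R$, it has a bounded holomorphic extension to some $\mathcal U(R,\delta)$.

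As in [KP, Ma], the majorant $\underline F$ of a germ $F$ at zero is obtained by taking the absolute value of each Taylor coefficient, in the variables $(\xi,\eta)$, of each component. The germ is *majorant analytic* if $\underline F$ converges and is bounded on some ball of $L^2_c$.

**Theorem 1.1.** *There is a bijection $\Phi:L^2(\mathbb T^2)\to\ell^2(\Lambda)$, $u\mapsto z=(z_k)$, with the following properties.*

*(i) $\Phi$ and $\Phi^{-1}$ are uniformly analytic. The map $\Phi$ is canonical and commutes with translations. Moreover $d\Phi(0)=\mathbb 1$ and $\|\Phi(u)\|=\|u\|$.*

*(ii) For every $s\ge0$, $\Phi$ is a real analytic diffeomorphism from $H^s$ onto $h^s$, and*

$$C_{s,R}^{-1}\|u\|_s\le\|\Phi(u)\|_s\le C_{s,R}\|u\|_s\qquad\text{whenever }\|u\|\le R .$$

*(iii) $\Phi^{\pm1}$ are tame majorant analytic at the origin. More precisely, there is $\rho_0>0$ such that for all $s\ge0$*

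$$\|\underline{\Phi^{\pm1}-\mathbb 1}(\zeta)\|_s\le C_s\rho^2\|\zeta\|_s\qquad\text{whenever }\|\zeta\|<\rho\le\rho_0 .$$

*(iv) $\Phi$ is a Birkhoff map for (1.1). On $h^1$,*

$$H\circ\Phi^{-1}(z)=\sum_k(k_1^2-k_2^2)|z_k|^2+\mathcal N(z),\qquad \frac{\partial\mathcal N}{\partial\bar z_k}=\nu_k(z)z_k ,$$

*where $\mathcal N:\ell^2\to\mathbb R$ and $\nu:\ell^2\to\ell^\infty(\Lambda,\mathbb R)$ are uniformly analytic and depend only on the actions $I_k=|z_k|^2$.*

*(v) $\pi I_k$ is the area of the $k$-th real oval of the Fermi curve of $u$, defined in Section 3.1.*

In particular, the areas of the ovals add up to $\pi\|u\|^2$, and every summable sequence of nonnegative areas occurs. The potentials with given areas form a compact torus, and the decay of the areas determines their Sobolev regularity exactly.

The theorem also integrates the equation.

**Corollary 1.2.** *For $u_0\in H^s$, $s\ge0$, let $z=\Phi(u_0)$ and*

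$$u(t):=\Phi^{-1}\Big(\big(e^{-it(k_1^2-k_2^2+\nu_k(z))}z_k\big)_k\Big).$$

*For $s>1$ this is the unique solution of (1.1) in $C(\mathbb R,H^s)$ with datum $u_0$. For every $s\ge0$ it is continuous in $(t,u_0)$, real analytic in $u_0\in H^s$, and almost periodic in $t$ with values in $H^s$. If $\|u_0\|,\|v_0\|\le R$, then for all $t$*

$$\|u(t)\|_s\le C_{s,R}\|u_0\|_s,\qquad \|u(t)-v(t)\|\le C_R(1+|t|)\|u_0-v_0\| .$$

For $s\le1$, solutions are thus understood as limits of smooth ones. The dependence of the constants on $R$ comes from a compactness argument and is not explicit.

We now compare with earlier work. Global Birkhoff maps are known for several equations on the circle, among them KdV [KaP], dNLS [GK] and Benjamin–Ono [GeK]. Two-sided norm estimates for dNLS are proved in [Mo]. If $\Gamma=\mathbb Z^2$, translation invariance shows that $\Phi$ restricts to a global Birkhoff map for dNLS. Item (iii) then gives the tame majorant estimate of [Ma] in Sobolev spaces, on a ball independent of $s$. We do not address the Fourier–Lebesgue and smoothing estimates of [Ma].

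On the plane, Nachman, Regev and Tataru [NRT], following Perry [Pe] and others, proved that the scattering transform of DS-II is a norm preserving canonical $C^1$ diffeomorphism of $L^2(\mathbb R^2)$. Theorem 1.1 is the periodic counterpart of their result. The scattering transform is its own inverse, and no such formula is at our disposal on the torus.

Spectral curves of doubly periodic operators were studied by Krichever [Kr] and by Feldman, Knörrer and Trubowitz [FKT]. For the Dirac operator and finite gap solutions of DS-II, see [Ta, GS]. Areas of ovals were used as coordinates on Harnack curves by Kenyon and Okounkov [KO].

Dispersive methods give local well-posedness of the hyperbolic–elliptic Davey–Stewartson system in $H^s(\mathbb T^2)$ for $s>1/2$ [Go]. For the hyperbolic cubic Schrödinger equation, analytic dependence on the data fails below $s=1/2$ [Wa]. For the elliptic cubic equation on the square torus, Sobolev norms can grow [CKSTT] and even diverge [Ch], so it has no Birkhoff map satisfying (i) and (ii).

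### 1.3 Scheme of the proof

We never construct angles, and we do not solve an inverse spectral problem. In Section 2 we state a global analogue of the Kuksin–Perelman theorem [KP]. It says that uniformly analytic commuting integrals with $2\pi$-periodic flows are the actions of a global Birkhoff map. The tame estimates follow from analyticity in $L^2$ and translation invariance alone.

In Section 3 we define the ovals by a two-dimensional Prüfer transformation and prove that their areas are uniformly analytic. By analytic continuation, all remaining identities need only be checked on Taylor series at zero. There they reduce to identities for a finite matrix model.

Appendix A proves the abstract theorem, Appendix B treats the matrix model, and Appendix C contains the critical elliptic estimates. All constants may depend on $\Gamma$.

## 2. A global tame Vey theorem

### 2.1 Uniformly analytic maps

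We use the following standard facts. A locally bounded map into $\ell^1$, $\ell^\infty$ or $h^s_c$ with holomorphic components is holomorphic. Holomorphic extensions to balls with real centers agree on overlaps. Hence a map is uniformly analytic once it extends to every complex ball $B(u_0,\delta)$ with $\|u_0\|\le R$, with radius and bound depending only on $R$.

Uniform analyticity is preserved by composition and, by Cauchy estimates, by differentiation. By Gronwall's inequality it passes from a vector field to its flow, provided real trajectories starting in a ball stay in a ball on bounded time intervals.

### 2.2 Translation invariance implies tameness

Translations act by $\mathsf t_y\zeta=(e^{ik\cdot y}\xi_k,e^{-ik\cdot y}\eta_k)_k$.

**Lemma 2.1.** *Let $R\ge0$ and let $F:\mathcal U(R,2\delta)\to L^2_c$ be holomorphic and $L$-Lipschitz. Assume that $F(0)=0$ and that $F$ commutes with translations. Then for every $s\ge0$, $F$ is holomorphic from $\mathcal U(R,\delta)\cap H^s_c$ to $H^s_c$, and*

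$$\|F(\zeta)\|_s\le CL\|\zeta\|_s,\qquad C=C(s,R/\delta).$$

*Proof.* The case $s=0$ is clear. Let $\zeta_{\le j}$ be the truncation of $\zeta$ to $|k|\le2^j$, with $\zeta_{\le-1}=0$, and put

$$\zeta_j=\zeta_{\le j}-\zeta_{\le j-1},\qquad F_j=F(\zeta_{\le j})-F(\zeta_{\le j-1}).$$

Fix $c>0$ with $(e^c-1)(R+\delta)\le\delta$. For $y\in\mathbb C^2$ with $|\operatorname{Im}y|\le c2^{-j}$, both $\mathsf t_y\zeta_{\le j}$ and $\mathsf t_y\zeta_{\le j-1}$ lie in $\mathcal U(R,2\delta)$. The commutation with $\mathsf t_y$ continues analytically to these $y$, component by component. Therefore $\|\mathsf t_yF_j\|\le Le^c\|\zeta_j\|$.

Take $y=\pm ic2^{-j}(1,0)$ and $y=\pm ic2^{-j}(0,1)$. We find that the $n$-th dyadic block of $F_j$ has norm at most $CL\exp(-c'2^{n-j})\|\zeta_j\|$. Now $F(\zeta)=\sum_jF_j$, and $\sum_{n\in\mathbb Z}2^{ns}\exp(-c'2^n)<\infty$ for $s>0$. Young's inequality gives the estimate, and holomorphy follows from local boundedness. ∎

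### 2.3 The abstract theorem

**Theorem 2.2.** *Let $I=(I_k):L^2\to\ell^1(\Lambda,\mathbb R)$ be uniformly analytic, and majorant analytic at zero. Assume:*

*(V1) $I_k(u)=|\xi_k|^2+O(\|u\|^3)$;*

*(V2) each $I_k$ is invariant under translations and under $u\mapsto e^{i\vartheta}u$, $\vartheta\in\mathbb R$;*

*(V3) the $I_k$ Poisson commute, and the flow of each $I_k$ is $2\pi$-periodic.*

*Then there is a bijection $\Phi$ satisfying (i)–(iii) of Theorem 1.1, with $|\Phi_k(u)|^2=I_k(u)$.*

By (V2), the flows in (V3) preserve $\|u\|$, so they are automatically global and uniformly analytic. Unlike the local theorem of [KP], Theorem 2.2 requires the integrals to be true actions. Its proof is in Appendix A.

## 3. Application to DS-II on $\mathbb T^2$

### 3.1 The ovals and their areas

Let $D=-i(\partial_1+i\partial_2)$ and $\bar D=-i(\partial_1-i\partial_2)$. Then

$$De_k=ke_k,\qquad \bar De_k=\bar ke_k,\qquad \overline{Df}=-\bar D\bar f .$$

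Put $\Pi f=f-\int f$, let $D^{-1}$ vanish on constants, and let $d=\min_{k\ne0}|k|$.

The *Fermi curve* of $\zeta$ is the set of $(p,q)\in\mathbb C^2$ for which the Dirac system

$$(p-D)m_1=um_2,\qquad(q+\bar D)m_2=\tilde um_1\tag{3.1}$$

has a nonzero solution on $\mathbb T^2$. The system is preserved by the substitution

$$(u,\tilde u,m_2,q)\mapsto(ue_{-k},\ \tilde ue_k,\ e_km_2,\ q-\bar k).\tag{3.2}$$

For real $\zeta$, with $(m_1,m_2)=(m,\bar m)$ and $(p,q)=(A,\bar A)$, it becomes

$$(A-D)m=u\bar m.\tag{3.3}$$

For $m=e^w$ this reads

$$A-Dw=u\,e^{-2i\operatorname{Im}w}.\tag{3.4}$$

For $1<\alpha<2$ let $1/\alpha^*=1/\alpha-1/2$. A subscript $0$ on a function space means zero average. The next lemma is proved in Appendix C. The point is that its constants depend only on $L^2$ norms.

**Lemma 3.1.** *Let $R>0$.*

*(i) For $\|b\|\le R$, the real-linear operator*

$$\mathcal A_b(\chi,a)=a-D\chi+b\operatorname{Im}\chi$$

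*is a bijection $W^{1,\alpha}_0\times\mathbb C\to L^\alpha$, and $\|\chi\|_{L^{\alpha^*}}+|a|\le C_{\alpha,R}\|\mathcal A_b(\chi,a)\|_{L^\alpha}$.*

*(ii) There is $\delta>0$ such that, for $\|u\|\le R$ and $\|u\|_{-1/2}\le\delta$, the operator*

$$\mathcal B_un=Dn+\Pi(u\bar n)$$

*is a bijection $W_0^{1,4/3}\to L_0^{4/3}$, and $\|n\|_{L^4}\le C_R\|\mathcal B_un\|_{L^{4/3}}$.*

**Lemma 3.2.** *For $u\in L^2$ and $\tau\in\mathbb R$, equation (3.4) has a unique solution $(w,A)\in H^1\times\mathbb C$ with $\int w=i\tau$. If $\|u\|\le R$, then $|A|\le R$, $\|Dw\|\le R$, and*

$$\|w(\tau)-w(\tau')\|_{L^8}+|A(\tau)-A(\tau')|\le C_R|\tau-\tau'| .$$

*Replacing $\tau$ by $\tau+\pi$ replaces $(w,A)$ by $(w+i\pi,A)$.*

*Proof.* The map $w\mapsto i\tau-D^{-1}(ue^{-2i\operatorname{Im}w})$ is continuous on $L^2$, and its range is bounded in $H^1$. Schauder's theorem gives a fixed point, and we set $A=\int ue^{-2i\operatorname{Im}w}$.

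Given solutions at $\tau$ and $\tau'$, write

$$u(e^{-2i\operatorname{Im}w}-e^{-2i\operatorname{Im}w'})=-b\operatorname{Im}(w-w'),\qquad |b|\le2|u| .$$

Then $\mathcal A_b\big(w-w'-i(\tau-\tau'),A-A'\big)=-(\tau-\tau')b$. Lemma 3.1(i) with $\alpha=8/5$ gives uniqueness and the Lipschitz bound. The last assertion follows from uniqueness. ∎

We define the *$k$-th oval* of $u$ to be the loop

$$\gamma_k:\ \mathbb R/\pi\mathbb Z\ni\tau\mapsto(p,q)=(A,\ \bar k+\bar A),\qquad A=A(\tau;ue_{-k}).$$

By (3.2) it lies on the Fermi curve. Put

$$
I_k=\frac1{2\pi i}\oint_{\gamma_k}p\,dq,\qquad S_k=\frac1{2\pi i}\oint_{\gamma_k}p^2\,dq,\qquad T_{kl}=\frac1{(2\pi i)^2}\oint_{\gamma_k}\oint_{\gamma_l}\frac{pp'}{q-q'}\,dq'dq .\tag{3.5}
$$

We use $T_{kl}$ only when the $q$-projections of the two loops lie in disjoint discs. The real number $\pi I_k$ is the signed area enclosed by the $q$-projection of $\gamma_k$. A translation or a constant phase rotation of $u$ merely shifts $\tau$, so (V2) holds.

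**Theorem 3.3.** *(i) The map $I=(I_k)$ satisfies the assumptions of Theorem 2.2.*

*(ii) The function $H_*:=H-\sum_k(k_1^2-k_2^2)I_k$ extends from $H^1$ to a uniformly analytic function on $L^2$, which is constant along the flow of each $I_k$.*

We first deduce the results of the introduction.

*Proof of Theorem 1.1.* Theorems 2.2 and 3.3(i) give (i)–(iii) and (v). The function $\mathcal N=H_*\circ\Phi^{-1}$ is uniformly analytic and invariant under rotation of each $z_k=x_k+iy_k$. Hence it depends only on the actions.

In particular $\mathcal N$ is even in $x_k$. Therefore $\partial_{x_k}\mathcal N=2\nu_kx_k$, with

$$\nu_k(z)=\tfrac12\int_0^1(\partial_{x_k}^2\mathcal N)(z^{k,t})\,dt,$$

where $z^{k,t}$ is $z$ with $x_k$ replaced by $tx_k$. This substitution preserves the sets $\mathcal U(R,\delta)$, so Cauchy estimates show that $\nu$ is uniformly analytic with values in $\ell^\infty$.

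Rotation invariance gives $x_k\partial_{y_k}\mathcal N=y_k\partial_{x_k}\mathcal N$, whence $\partial_{\bar z_k}\mathcal N=\nu_kz_k$. Thus $\nu_k$ is invariant under all rotations where $z_k\ne0$, and by continuity everywhere. ∎

*Proof of Corollary 1.2.* Continuity, analyticity and the two bounds follow from (i), (ii) and (iv).

If $u_0\in H^2$, then $z(t)=\Phi(u(t))$ belongs to $C(\mathbb R,h^2)\cap C^1(\mathbb R,\ell^2)$ and solves Hamilton's equations for $H\circ\Phi^{-1}$. Since $\Phi$ is canonical, $\omega(\dot u,v)=dH(u)v$ for all $v\in H^1$, which is (1.1). For $s>1$ the nonlinearity is locally Lipschitz on $H^s$. This gives uniqueness and allows passage to the limit in Duhamel's formula.

Finally, $z(t)$ is a uniform limit in $h^s$ of its finite truncations, and $\Phi^{-1}$ is uniformly continuous on the compact set $\{z':|z'_k|\le|z_k|\ \forall k\}$. So $u(t)$ is a uniform limit of quasi-periodic functions. ∎

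### 3.2 Analytic continuation of the ovals

Define the discrete maximal function

$$\mathcal M_k(\zeta)=\sup_{N\ge1}N^{-2}\sum_{|l-k|\le N}(|\xi_l|+|\eta_l|).$$

The maximal theorem gives $\sum_k\mathcal M_k^2\le C\|\zeta\|^2$.

**Proposition 3.4.** *For every $R$ there are $\delta,C_0>0$ with the following property. Let $u_0\in L^2$ with $\|u_0\|\le R$. Call $k$ good if $\|u_0e_{-k}\|_{-1/2}\le\delta$, and bad otherwise. There are at most $C_0$ bad sites. For $\zeta\in B(u_0,\delta)$ there are Lipschitz loops $\tau\mapsto(p_k,q_k)(\tau;\zeta)$, holomorphic in $\zeta$, such that:*

*(a) for real $\zeta$, the $k$-th loop is $\gamma_k$ composed with a continuous circle map of degree one;*

*(b) $|p_k|$ and $|q_k-\bar k|$ are at most $C_0$ for all $k$, and at most $d/4$ for good $k$;*

*(c) the Lipschitz constants $L_k(\zeta)$ of the loops satisfy $\sum_kL_k^2\le C_0$.*

*Proof.* The sequence $\|u_0e_{-k}\|_{-1/2}^2$ is the convolution of $|\hat u_0|^2\in\ell^1$ with $(1+|l|)^{-1}\in\ell^3$. So there are at most $C(R/\delta)^6$ bad sites. In constructing a loop we may assume $k=0$, by (3.2). All constants below depend only on $R$.

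*Step 1: bad sites.* Let $(w_0,A_0)$ be given by Lemma 3.2 for $(u_0,\tau)$, and put $f_\tau=e^{-2i\operatorname{Im}w_0}$. We look for a solution of (3.3) of the form

$$m=e^{w_0}(1+\chi),\qquad A=A_0+a,\qquad \textstyle\int\chi=0 .$$

The equation becomes

$$\mathcal A_{2iu_0f_\tau}(\chi,a)=f_\tau(u-u_0)(1+\bar\chi)-a\chi.\tag{3.6}$$

It is polynomial over $\mathbb R$, so it makes sense in the complexified spaces. Apply Lemma 3.1(i) with $\alpha=8/5$. For small $\delta$, the contraction principle in the complexification of $L^8\times\mathbb C$ gives a unique solution of size $O(\delta)$. It is holomorphic in $\zeta$ and $\pi$-periodic in $\tau$.

Now subtract the equations for $\tau$ and $\tau'$, and use Lemma 3.1(i) with $\alpha=4/3$. We have $\|f_\tau-f_{\tau'}\|_{L^8}\le C|\tau-\tau'|$ and $L^2\cdot L^8\cdot L^8\subset L^{4/3}$. Hence $X=\|\chi-\chi'\|_{L^4}+|a-a'|$ satisfies

$$X\le C|\tau-\tau'|+C\delta X .$$

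The complexification $(p,q)$ of $(A,\bar A)$ is therefore a bounded loop with bounded Lipschitz constant.

*Step 2: good sites.* We perform a Lyapunov–Schmidt reduction of (3.1) on a bidisc $|p|,|q|\le r$, where $r\le d/4$. It works on the whole $\delta$-neighborhood of the convex set of real potentials

$$\mathcal G=\{\|u\|\le R,\ \|u\|_{-1/2}\le\delta\}.$$

Write $m_j=\mu_j+n_j$, with $\mu_j\in\mathbb C$ and $\int n_j=0$. Applying $\Pi$ to (3.1) gives

$$(p-D)n_1-\Pi(un_2)=\mu_2\Pi u,\qquad(q+\bar D)n_2-\Pi(\tilde un_1)=\mu_1\Pi\tilde u.\tag{3.7}$$

The left side is the complexification of $-\mathcal B_v$ for some $v\in\mathcal G$, plus an operator $L^4\to L^{4/3}$ of norm $O(r+\delta)$. By Lemma 3.1(ii) it is uniformly invertible when $r$ and $\delta$ are small. We fix such an $r$.

Let $\mathsf R_1=(p-D)^{-1}\Pi$ and $\mathsf R_2=(q+\bar D)^{-1}\Pi$. Let $\varrho$ be the largest $L^4$ norm of $\mathsf Ru$ or $\mathsf R\tilde u$, where $\mathsf R$ runs over these two operators and their transposes. Sobolev embedding and Lemma C.2 give two bounds:

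$$\varrho\le C\|\zeta\|_{-1/2},\qquad\varrho^2\le C\mathcal M_0(\zeta).$$

The difference $n-(\mu_2\mathsf R_1u,\ \mu_1\mathsf R_2\tilde u)$ solves (3.7) with right side $\big(\mu_1\Pi(u\mathsf R_2\tilde u),\ \mu_2\Pi(\tilde u\mathsf R_1u)\big)$. Consequently $\|n\|_{L^4}\le C\varrho|\mu|$.

Since $n_2=\mathsf R_2(\mu_1\tilde u+\tilde un_1)$, the average of the first equation in (3.1) is

$$p\mu_1=\mu_2\xi_0+\mu_1\int u\,\mathsf R_2\tilde u+\int(\mathsf R_2^tu)\,\tilde u\,n_1 .$$

The last term is $O(\varrho^2|\mu|)$. The second equation is treated in the same way. With $t=\mu_1/\mu_2$, system (3.1) is thus equivalent to

$$p=c+g/t,\qquad q=\tilde c+\tilde g\,t.\tag{3.8}$$

Here $c,\tilde c,g,\tilde g$ are holomorphic functions of $(p,q,\zeta)$, and

$$|c|+|\tilde c|+|g-\xi_0|+|\tilde g-\eta_0|\le C\|\zeta\|_{-1/2}^2,\qquad|g|+|\tilde g|\le C\mathcal M_0(\zeta).\tag{3.9}$$

Decrease $\delta$ so that these four functions are bounded by $r/100$. For $1/2\le|t|\le2$, Cauchy estimates show that the right side of (3.8) is a contraction of the bidisc of radius $r/2$. Its fixed point is holomorphic in $(t,\zeta)$, and differentiating (3.8) gives

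$$|\partial_tp|+|\partial_tq|\le C\mathcal M_0(\zeta).\tag{3.10}$$

Our loop is given by $\mu=(e^{i\tau},e^{-i\tau})$, that is, $t=e^{2i\tau}$. For real $\zeta$, the symmetry $(m_1,m_2,p,q)\mapsto(\bar m_2,\bar m_1,\bar q,\bar p)$ and uniqueness show that it consists of solutions of (3.3).

Undoing (3.2), we have $L_k\le C\mathcal M_k$ at good sites and $L_k\le C$ at bad sites. This proves (b) and (c).

*Step 3: proof of (a).* By Lemma C.1, a nonzero solution $m\in W^{1,4/3}$ of (3.3) has the form $m=c_0e_le^h$, where $c_0\ne0$ and

$$\beta=A-u\bar m/m,\qquad l=\textstyle\int\beta\in\Lambda,\qquad h=D^{-1}\beta .$$

In particular $m\ne0$ almost everywhere. By dominated convergence, $\beta\in L^2$ depends continuously on the solution $(u,m,A)\in L^2\times L^2\times\mathbb C$. The same then holds for $l$, $h$ and $c_0$.

The real solutions found in each step form a continuous family over a connected set of $(\tau,u)$. We have $l=0$ and $c_0=e^{i\tau}$ at $u=u_0$ in Step 1, and at $u=0$ in Step 2. Hence $l=0$ throughout, and $\tau\mapsto\arg c_0$ is a degree one map of $\mathbb R/\pi\mathbb Z$. Uniqueness in Lemma 3.2 gives $A=A(\arg c_0;u)$. ∎

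For real $\zeta$, the loop in (a) and $\gamma_k$ are rectifiable plane loops which are homotopic within a null set. They have the same winding numbers almost everywhere, so by Green's formula smooth one-forms have the same integrals over them. Evaluating (3.5) on the loops of Proposition 3.4 therefore gives holomorphic extensions of $I_k$, $S_k$ and $T_{kl}$. Subtracting a constant from the integrand, we obtain

$$|I_k|+|S_k|\le CL_k^2.\tag{3.11}$$

In particular, $I:L^2\to\ell^1$ is uniformly analytic.

### 3.3 Proof of Theorem 3.3

The algebraic input is the following statement, proved in Appendix B.

**Proposition 3.5.** *Let $u$ be a trigonometric polynomial. At the potential $\varepsilon u$, the following hold as identities of power series in $\varepsilon$.*

*(a) $I_k=\varepsilon^2|\xi_k|^2+O(\varepsilon^4)$.*

*(b) The flow of $I_k$ is $2\pi$-periodic and conserves every $I_l$ and $T_{lj}$.*

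*(c) With sums that are finite at each order,*

$$H=\operatorname{Re}\sum_k(k^2I_k+kS_k),\qquad S_k=2\sum_{l\ne k}T_{kl},\qquad T_{kl}=-T_{lk}.$$

*Proof of Theorem 3.3(i).* The $I_k$ and their flows are analytic on $L^2$, and trigonometric polynomials are dense. Hence (a) and (b) imply (V1) and (V3) on all of $L^2$. It remains to prove majorant analyticity.

Near $\zeta=0$, system (3.7) is solved by a Neumann series. In that series replace $\mathsf R_1$ and $\mathsf R_2$ by $(|D|-p)^{-1}\Pi$ and $(|D|-q)^{-1}\Pi$. This produces series in $(p,q,\xi,\eta)$ with nonnegative coefficients which dominate those of $c,\tilde c,g,\tilde g$. They still obey (3.9), because Lemma C.2 covers these multipliers.

Let $(p^*,q^*)$ solve the corresponding system (3.8). By iteration, it dominates $(p,q)$ as a series in $\xi,\eta,t,t^{-1}$. By (3.10), its Laurent coefficients in $t$ satisfy, at site $k$,

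$$|p^*_n|+|q^*_n|\le C2^{-|n|}\mathcal M_k,\qquad n\ne0 .$$

Since $I_k=\sum_nn\,p_{-n}q_n$, we get $|\underline{I_k}|\le C\mathcal M_k^2$, which is summable in $k$. ∎

*Proof of Theorem 3.3(ii).* By (i) and Theorem 2.2, $H_*$ is analytic on $H^1$. The series $\sum kS_k$ is not controlled by (3.11), so we symmetrize it.

Fix $u_0$ with $\|u_0\|\le R$. Join two sites $k,l$ if one of them is bad and $|k-l|\le4C_0$. This graph has a bounded number of edges, so its components have diameter at most $C_R$. Choose a point in each component, and let $\kappa_k$ be the point chosen in the component of $k$. Then

$$|k-\kappa_k|\le C_R,\qquad|\kappa_k-\kappa_l|\le C_R|k-l| .$$

Let $\mathcal V$ be the union of the balls $B(tu_0,\delta)$, $0\le t\le1$. On $\mathcal V$ define

$$F=\sum_k(k-\kappa_k)S_k+\sum_{\kappa_k\ne\kappa_l}(\kappa_k-\kappa_l)T_{kl}.$$

Sites that are good for $u_0$ are good for $tu_0$. So if $\kappa_k\ne\kappa_l$, Proposition 3.4(b) places the loops $q_k$ and $q_l$ in discs at distance at least $|k-l|/2$ from each other. By Cauchy's theorem we may then subtract constants from $p$ and $p'$ in $T_{kl}$. This gives

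$$|T_{kl}|\le CL_k^2L_l^2/|k-l| .$$

Together with (3.11), it shows that $F$ is holomorphic on $\mathcal V$ and bounded by a constant depending only on $R$.

By Proposition 3.5(c), $F$ has Taylor series $\sum kS_k$ on trigonometric polynomials. Hence $\operatorname{Re}F$ and $H_*$ have the same Taylor series at zero. They therefore agree on the convex set of real points of $\mathcal V\cap H^1_c$. By density of $H^1$, these local extensions fit together into a uniformly analytic function on $L^2$.

Taking $u_0=0$ gives $H_*=\operatorname{Re}\sum_{k\ne l}(k-l)T_{kl}$ near zero. By Proposition 3.5(b), $H_*$ is conserved by the flow of each $I_k$ near zero, and hence everywhere by analyticity. ∎

## Appendix A. Proof of Theorem 2.2

In finite dimensions, linearization by an invariant Euler-like vector field is a known device; see [Me], and [KT] for related global results on torus actions. Uniform analyticity allows us to use it on the whole Hilbert space.

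*Step 1: the torus action.* For $\theta\in\ell^\infty(\Lambda,\mathbb R)$, let $X_\theta$ be the Hamiltonian field of $\sum\theta_kI_k$, and let $\phi_\theta$ be its time one map. By (V2), $\phi_\theta$ preserves the norm. It is canonical and uniformly analytic, with bounds uniform for bounded $\theta$.

The operator $dI(u):L^2\to\ell^1$ is compact, because weakly convergent sequences in $\ell^1$ converge in norm. So if $\theta^n\to\theta$ boundedly and componentwise, then $X_{\theta^n}(u)\to X_\theta(u)$ in norm. Gronwall's inequality and dominated convergence give $\phi_{\theta^n}(u)\to\phi_\theta(u)$.

By (V3), $\phi_{\theta+\theta'}=\phi_\theta\phi_{\theta'}$, and $\phi_\theta$ is the identity when all $\theta_k\in2\pi\mathbb Z$. This holds first for finitely supported sequences, and then for all bounded ones by continuity. We obtain a continuous action of the compact group $\mathbb T^\Lambda=(\mathbb R/2\pi\mathbb Z)^\Lambda$.

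*Step 2: an invariant radial field.* Average the pullbacks of the vector field $u\mapsto u$ with respect to Haar measure:

$$E(u)=\int_{\mathbb T^\Lambda}d\phi_{-\theta}(\phi_\theta u)[\phi_\theta u]\,d\theta .\tag{A.1}$$

At real points the integrand is continuous in $\theta$, being a uniform limit of difference quotients. By Vitali's theorem the same holds on the complex neighborhoods. Thus $E$ is uniformly analytic and invariant under the action.

Each pullback satisfies the following linear conditions, and hence so does $E$:

$$E(u)=u+O(\|u\|^2),\qquad\operatorname{Re}\int\bar u\,E(u)=\|u\|^2,\qquad\mathcal L_E\omega=2\omega .$$

Its flow $\psi^t$ is therefore global and uniformly analytic, with

$$\|\psi^tu\|=e^t\|u\|,\qquad(\psi^t)^*\omega=e^{2t}\omega .$$

*Step 3: the map $\Phi$.* On a small complex ball and for $t\ge0$, we have $\|\psi^{-t}\zeta\|\le2e^{-t}\|\zeta\|$. Consequently $\frac{d}{dt}(e^t\psi^{-t}\zeta)=O(e^{-t}\|\zeta\|^2)$, and

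$$\Phi:=\lim_{t\to+\infty}e^t\psi^{-t}$$

exists uniformly on that ball. It is holomorphic and tangent to the identity, so it has a local inverse $\Xi$.

The limit satisfies $\Phi=e^T\Phi\circ\psi^{-T}$. Since $\psi^{-T}$ contracts any given real ball into the small one for large $T$, the limit exists on all of $L^2$. It is injective, uniformly analytic, canonical and norm preserving. On any real ball its inverse is $z\mapsto\psi^T(\Xi(e^{-T}z))$ with $T$ large, which is also uniformly analytic.

Let $\phi$ be an analytic map which fixes zero and commutes with $\psi^t$. Passing to the limit in $e^t\psi^{-t}\phi(u)=e^t\phi(\psi^{-t}u)$ gives

$$\Phi\circ\phi=d\phi(0)\circ\Phi .$$

By (V1), $\Phi$ thus conjugates $\phi_\theta$ to $z_k\mapsto e^{-i\theta_k}z_k$. The functions $I_k$ and $|\Phi_k|^2$ have the same Hamiltonian field and vanish at zero, so they coincide.

By (V2), translations and phase rotations preserve $E$, so they commute with $\Phi$. This proves (i). Lemma 2.1 applied to $\Phi^{\pm1}$ proves (ii).

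*Step 4: majorants.* For $|\theta_k|\le\pi$, all the fields $X_\theta$ are dominated coefficientwise by the single analytic field $\pi(\partial_\eta,\partial_\xi)\sum_k\underline{I_k}$. By Picard iteration, all $\phi_\theta$ are dominated by its time one map. Hence $E$ is majorant analytic, by (A.1).

The inverse $\Xi$ satisfies $d\Xi(z)z=E(\Xi(z))$. In degree $n\ge2$ this reads

$$(n-1)\Xi_n=[(E-\mathbb 1)\circ\Xi]_n .$$

So $\Xi$ is dominated by the solution of $\Xi^*=\mathbb 1+\underline{(E-\mathbb 1)}\circ\Xi^*$. Likewise $\Phi$ is dominated by the solution of $\Phi^*=\mathbb 1+(\Xi^*-\mathbb 1)\circ\Phi^*$. Both are analytic near zero by the implicit function theorem.

The maps $\Phi^{\pm1}$ are odd. Thus $\underline{\Phi^{\pm1}-\mathbb 1}$ has Lipschitz constant $O(\rho^2)$ on the ball of radius $2\rho$. It also commutes with translations, since that property only restricts which monomials occur. Lemma 2.1 with $R=0$ gives (iii). ∎

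## Appendix B. Proof of Proposition 3.5

### B.1 Reduction to an eigenvalue

Let $u$ have frequencies in $|k|\le L$. Take $r$ from Step 2 of Proposition 3.4, with $u_0=0$. For small $\varepsilon$ and $\operatorname{dist}(\bar q,\Lambda)>r/4$, the operator

$$D+\varepsilon^2u(q+\bar D)^{-1}\bar u$$

is a small bounded perturbation of the normal operator $D$. It has exactly one eigenvalue $\lambda(q)$ of modulus less than $d/2$. Its Taylor coefficients in $\varepsilon$ are rational in $q$, vanish at infinity, and have finitely many poles, all at points $\bar k$; see (B.2) below. The leading term is $\varepsilon^2\sum_k|\xi_k|^2/(q-\bar k)$.

Write $\operatorname{res}_kf=\frac1{2\pi i}\oint_{|q-\bar k|=r/2}f\,dq$, and let $\lambda^{(l)}$ be the polar part of $\lambda$ at $\bar l$. We claim that, as power series,

$$I_k=\operatorname{res}_k\lambda,\qquad S_k=\operatorname{res}_k\lambda^2,\qquad T_{kl}=\operatorname{res}_k(\lambda\lambda^{(l)}).\tag{B.1}$$

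By continuity of Taylor coefficients, we may assume $\xi_k,\xi_l\ne0$. By (3.9), the right side of (3.8) at site $k$ equals $(0,\varepsilon\bar\xi_kt)+O(\varepsilon)$, uniformly on the bidisc and for

$$1\le|t|\le r/(2\varepsilon|\xi_k|).$$

It is therefore a contraction of the bidisc of radius $3r/4$, and the fixed point continues holomorphically to this annulus. On the outer boundary, $q$ is $O(\varepsilon)$-close to the circle $|q-\bar k|=r/2$, traversed once. There $p=\lambda(q)$, as one sees by eliminating $m_2$ from (3.1). Cauchy's theorem in $t$ proves (B.1).

This gives (a). Next, $\lambda=\sum_l\lambda^{(l)}$, and $(\lambda^{(k)})^2$ has no residue. Hence $S_k=2\sum_{l\ne k}T_{kl}$. The antisymmetry of $T_{kl}$ is clear from (3.5).

### B.2 A finite model

The following model is of the type studied in [AHP]. Let $\Omega\subset\Lambda$ be finite. Let $U=(U_{ab})$ and $V=(V_{ba})$ be small complex matrices indexed by $\Omega$, with columns $U_b$ and rows $V_b$ respectively. Put

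$$\mathsf A=\operatorname{diag}(a)_{a\in\Omega},\qquad N(q)=\mathsf A+\sum_b\frac{U_bV_b}{q+\bar b}.$$

Away from the poles, $N(q)$ has a simple eigenvalue $\lambda_a(q)$ near each $a$, with spectral projector $P_a(q)$. The perturbation series [Ka, II.2] is

$$
\lambda_a(q)=a+\sum_{n\ge1}\frac1n\sum_{a_i,b_i\in\Omega}\operatorname*{Res}_{p=a}\prod_{i=1}^n\frac{U_{a_ib_i}V_{b_ia_{i+1}}}{(p-a_i)(q+\bar b_i)},\qquad a_{n+1}=a_1.\tag{B.2}
$$

Define

$$I_{ab}=\operatorname{res}_{-b}(\lambda_a-a),\qquad S_{ab}=\operatorname{res}_{-b}(\lambda_a-a)^2 .$$

**Lemma B.1.** *Let $K=\sum_{a-b=k}I_{ab}$. Near zero, the flow*

$$i\dot U_{ab}=\partial K/\partial V_{ba},\qquad-i\dot V_{ba}=\partial K/\partial U_{ab}$$

*conserves every $\lambda_a(q)$ and is $2\pi$-periodic.*

*Proof.* We use the factorization method [RS]. Let $\mathcal C$ be the union of the circles $|q+\bar b|=r/2$, $b\in\Omega$. On the circle of $b$, put $Y=P_{b+k}$ if $b+k\in\Omega$, and $Y=0$ otherwise. Let $M_+$ and $M_-$ be the restrictions of

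$$M(q)=\frac1{2\pi i}\oint_{\mathcal C}\frac{Y(q')}{q'-q}\,dq'$$

to the inside and the outside of $\mathcal C$. Then $M_+-M_-=Y$ on $\mathcal C$, and $M_-(\infty)=0$. Since $d\lambda_a=\operatorname{tr}(P_a\,dN)$, the equations of motion are

$$i\dot U_b=M_+(-\bar b)U_b,\qquad-i\dot V_b=V_bM_+(-\bar b).\tag{B.3}$$

As $[Y,N]=0$, the commutators $[M_\pm,N]$ glue to a rational function. It vanishes at infinity and has the same polar parts as $i\dot N$. Hence $i\dot N=[M_\pm,N]$.

Let $G_\pm(t,q)$ solve $i\dot G_\pm=M_\pm G_\pm$, with $G_\pm(0,q)=1$. Then $N(t)=G_-N(0)G_-^{-1}$, which proves conservation of the eigenvalues. It also gives $Y(t)=G_-Y(0)G_-^{-1}$ on $\mathcal C$. Therefore, on $\mathcal C$,

$$i\frac d{dt}(G_-^{-1}G_+)=G_-^{-1}Y(t)G_+=Y(0)\,G_-^{-1}G_+,\qquad\text{so}\qquad G_-^{-1}G_+=e^{-itY(0)} .$$

Since $Y(0)$ is a projector, the right side equals $1$ at $t=2\pi$. So $G_\pm(2\pi,\cdot)$ glue to an entire function equal to $1$ at infinity, and $G_+(2\pi,\cdot)=1$. By (B.3),

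$$U_b(t)=G_+(t,-\bar b)U_b(0),\qquad V_b(t)=V_b(0)G_+(t,-\bar b)^{-1}.$$

Periodicity follows. ∎

**Lemma B.2.** *With $W=VU$,*

$$\sum_{a,b}\big[(a-b)^2I_{ab}+(a-b)S_{ab}\big]=\sum_{a,b}(a-b)^2U_{ab}V_{ba}+\sum_{b\ne b'}\frac{b-b'}{\bar b-\bar b'}W_{bb'}W_{b'b}.$$

*Proof.* At infinity, $\lambda_a-a=(UV)_{aa}/q+O(q^{-2})$. Hence

$$\sum_bI_{ab}=(UV)_{aa},\qquad\sum_bS_{ab}=0 .$$

The residues of $\operatorname{tr}N$ and $\operatorname{tr}N^2$ at $-\bar b$ give

$$\sum_aI_{ab}=W_{bb},\qquad\sum_a(2aI_{ab}+S_{ab})=2V_b\mathsf AU_b+2\sum_{b'\ne b}\frac{W_{bb'}W_{b'b}}{\bar b'-\bar b}.$$

Multiply these four identities by $a^2$, $a$, $b^2$ and $-b$ respectively, sum, and symmetrize in $b,b'$. ∎

### B.3 Return to the torus

Formula (B.2) is a sum over closed paths. Its coefficients do not depend on $\Omega$, and they are unchanged if all indices are translated by $j$ and $q$ by $-\bar j$.

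It also applies to $\Omega=\Lambda$ and the Toeplitz matrices $U_{ab}=\xi_{a-b}$, $V_{ba}=\eta_{a-b}$. In that case $\lambda_0=\lambda$, and by (B.1) we have $I_{ab}=I_{a-b}$ and $S_{ab}=S_{a-b}$. The chain rule and translation invariance give

$$\frac{\partial I_k}{\partial\eta_{a-b}}=\sum_j\frac{\partial I_{0,-k}}{\partial V_{b+j,a+j}}=\frac{\partial K}{\partial V_{ba}},$$

and similarly $\partial I_k/\partial\xi_{a-b}=\partial K/\partial U_{ab}$.

Now let $\Omega$ be the set of lattice points in a large disc. Start the flow of Lemma B.1 from the truncated Toeplitz matrices of $\varepsilon u$. Let $(\xi(t),\eta(t))$ be the flow of $I_k$ starting from $\varepsilon u$. We claim that the coefficients of $\varepsilon^n$ in $U_{ab}(t)$ and $V_{ba}(t)$:

- vanish if $|a-b|>nL$;
- equal those of $\xi_{a-b}(t)$ and $\eta_{a-b}(t)$ if $a$ or $b$ is at distance more than $nL$ from $\Lambda\setminus\Omega$.

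This follows by induction on $n$. In both systems, the coefficient of order $n$ solves the same scalar linear equation. The forcing is a sum over paths from $a$ to $b$ whose edges carry orders $n_i<n$, with $\sum n_i=n$. An edge of order $n_i$ has length at most $n_iL$. It also has an endpoint within $(n-n_i)L$ of $a$, and an endpoint within $(n-n_i)L$ of $b$. So the induction hypothesis applies to every factor.

For a given order, take $\Omega$ large enough. Lemma B.1 then shows that, to that order, the flow of $I_k$ is periodic and conserves $\lambda$. With (B.1) this proves (b).

Finally, apply Lemma B.2 to the truncated Toeplitz matrices. At a fixed order, all summands have bounded range and are bounded independently of $\Omega$. Away from the boundary they equal their Toeplitz values, and there $W_{bb'}=\varepsilon^2\widehat{|u|^2}(b-b')$. Divide by $|\Omega|$, let $\Omega$ increase to $\Lambda$, and take real parts. This gives the formula for $H$ in (c). ∎

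## Appendix C. Technical results

### C.1 The similarity principle in $L^2$

Write $(f)_B$ for the average of $f$ over a disc $B\subset\mathbb R^2$. We use two classical results. First, Trudinger's inequality [Tr] gives, for every $\sigma>0$,

$$\big(e^{\sigma|h-(h)_B|}\big)_B\le C\exp\big(C\sigma^2\|\nabla h\|_{L^2(B)}^2\big).\tag{C.1}$$

Second, let $1<\alpha<2$, let $\alpha'$ be the conjugate exponent, and suppose that a weight $\mathsf w$ satisfies

$$\sup_B(\mathsf w^{\alpha^*})_B^{1/\alpha^*}(\mathsf w^{-\alpha'})_B^{1/\alpha'}\le K .$$

Then by the theorem of Muckenhoupt and Wheeden [MW],

$$\|\mathsf w\,(|x|^{-1}*F)\|_{L^{\alpha^*}(\mathbb R^2)}\le C_{\alpha,K}\|\mathsf wF\|_{L^\alpha(\mathbb R^2)}.\tag{C.2}$$

The similarity principle with $L^2$ coefficients, and its connection with Muckenhoupt weights, were developed in [BBC].

**Lemma C.1.** *Let $f\in W^{1,\alpha}(\mathbb T^2)$ satisfy $Df=\beta f+F$, with $\|\beta\|\le R$. Then*

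$$\|f\|_{L^{\alpha^*}}\le C_{\alpha,R}\big(\|F\|_{L^\alpha}+\|f\|_{L^2}\big).$$

*If $F=0$ and $f\not\equiv0$, then $l=\int\beta$ belongs to $\Lambda$, and $f=c_0e_le^h$ with $h=D^{-1}\beta$ and $c_0\ne0$.*

*Proof.* We have $\|h\|_1\le CR$. By (C.1), $e^{\pm h}$ is bounded in every $L^\sigma$, $\sigma<\infty$. Moreover, the periodic weight $\mathsf w=|e^h|$ satisfies the hypothesis of (C.2) with $K=K(\alpha,R)$: use (C.1) on small discs and periodicity on large ones.

The kernel of $D^{-1}$ is bounded by $C/\operatorname{dist}(x,y)$. Hence $e^hD^{-1}e^{-h}$ maps $L^\alpha$ to $L^{\alpha^*}$ with norm at most $C_{\alpha,R}$.

The function $e^{-h}f$ lies in $W^{1,1}$ and satisfies $D(e^{-h}f)=e^{-h}(lf+F)$. Thus

$$f=e^h\int e^{-h}f+e^hD^{-1}e^{-h}(lf+F),$$

which gives the estimate. If $F=0$, then $e^{-h}f$ is an eigenfunction of $D$ with eigenvalue $l$. ∎

### C.2 Proof of Lemma 3.1

*Bijectivity of $\mathcal A_b$.* The operator $\mathcal A_0$ is invertible. The difference $\mathcal A_b-\mathcal A_0$ is compact, as one sees by approximating $b$ in $L^2$ by bounded functions. So it suffices to show that the cokernel is trivial.

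Let $f\in L^{\alpha'}$ satisfy $\operatorname{Re}\int\bar f\,\mathcal A_b(\chi,a)=0$ for all $(\chi,a)$. Then $\int f=0$, so $f=(\partial_1+i\partial_2)\varphi$ for some $\varphi$ of zero average. Testing with real $\chi$ shows that $\varphi$ is real. Testing with imaginary $\chi$, and viewing $b$ as a vector field, gives

$$\Delta\varphi+b\cdot\nabla\varphi=\kappa$$

for a constant $\kappa$. Thus $\varphi\in W^{2,\sigma}$, where $1/\sigma=1/2+1/\alpha'$ and $1<\sigma<2$.

We first show that $\kappa=0$. Take smooth $b_n\to b$ in $L^2$. Each $b_n$ is the sum of a uniformly bounded function and a function that is uniformly small in $L^2$. So for a large constant $\mu$, the operators $\Delta-\mu+b_n\cdot\nabla:W^{2,\sigma}\to L^\sigma$ are uniformly invertible. Solve

$$\Delta\varphi_n+b_n\cdot\nabla\varphi_n=\kappa+\mu(\varphi_n-\varphi).$$

Then $\varphi_n\in C^2$, and $\varphi_n\to\varphi$ in $W^{2,\sigma}$, hence uniformly. Evaluating the equation at a maximum and at a minimum of $\varphi_n$, and letting $n\to\infty$, gives $\kappa=0$.

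Now $|D\bar f|=|\Delta\varphi|\le|b||f|$. If $f\not\equiv0$, Lemma C.1 gives $f=e^Z$, with $\nabla Z\in L^2(\mathbb T^2)$. By (C.1) and Poincaré's inequality,

$$\big(|e^{Z-(Z)_B}-1|\big)_B\to0$$

uniformly as the radius of $B$ tends to zero. Hence $(f)_B\ne0$ for every disc $B$ of some fixed small radius. But $(f)_{B+x}$ is the gradient of the periodic $C^1$ function $x\mapsto(\varphi)_{B+x}$, which has a critical point. This contradiction proves $f=0$.

*The uniform bound.* Suppose it fails. Then there are sequences with

$$\|b_j\|\le R,\qquad\|\chi_j\|_{L^{\alpha^*}}+|a_j|=1,\qquad\mathcal A_{b_j}(\chi_j,a_j)\to0\ \text{ in }L^\alpha .$$

The $\chi_j$ are bounded in $W^{1,\alpha}$. Along a subsequence, $b_j\rightharpoonup b$ in $L^2$, $a_j\to a$, and $\chi_j\to\chi$ strongly in $L^2$. The limit solves $\mathcal A_b(\chi,a)=0$, so $\chi=0$ and $a=0$.

Apply Lemma C.1 with $\beta=b_j\operatorname{Im}\chi_j/\chi_j$, defined as zero where $\chi_j=0$. It gives $\|\chi_j\|_{L^{\alpha^*}}\to0$, a contradiction.

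*The operator $\mathcal B_u$.* If the estimate in (ii) fails, there are sequences with

$$\|u_j\|\le R,\qquad\|u_j\|_{-1/2}\to0,\qquad\|n_j\|_{L^4}=1,\qquad\mathcal B_{u_j}n_j\to0\ \text{ in }L^{4/3}.$$

Then $u_j\rightharpoonup0$. As above, a subsequence of $n_j$ converges in $L^2$ to a solution of $Dn=0$ with zero average, that is, to zero. Lemma C.1 again gives a contradiction. Since $\mathcal B_u$ is Fredholm of index zero, the estimate implies bijectivity. ∎

### C.3 A maximal function estimate

The following is the periodic version of [NRT, Theorem 2.1], and the proof is theirs.

**Lemma C.2.** *Let $|p|\le d/4$. Let $\mathsf R$ be the Fourier multiplier which vanishes at $l=0$ and equals $(p\pm l)^{-1}$, $(p\pm\bar l)^{-1}$ or $(|l|-p)^{-1}$ for $l\ne0$. Then*

$$\|\mathsf Ru\|_{L^4}^2+\|\mathsf R\tilde u\|_{L^4}^2\le C\|\zeta\|\,\mathcal M_0(\zeta).$$

*Proof.* Each symbol is smooth and of order $-1$ on $|l|\ge d/2$. Let $\mathsf R_N$ be its smooth dyadic piece at frequency $N$, and let $Mu$ be the Hardy–Littlewood maximal function. Summing Fourier coefficients, or estimating the convolution kernel, gives

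$$|\mathsf R_Nu(x)|\le C\min\big(N\mathcal M_0,\ N^{-1}Mu(x)\big).$$

Summation over dyadic $N$ yields $|\mathsf Ru|^2\le C\mathcal M_0\,Mu$. Take the $L^2$ norm and use the maximal theorem. The same argument applies to $\tilde u$. ∎

## References

[AHP] M. R. Adams, J. Harnad, E. Previato, Isospectral Hamiltonian flows in finite and infinite dimensions I, *Comm. Math. Phys.* 117 (1988).

[BBC] L. Baratchart, A. Borichev, S. Chaabi, Pseudo-holomorphic functions at the critical exponent, *J. Eur. Math. Soc.* 18 (2016).

[Ch] X. Chen, Infinite cascades for the defocusing cubic nonlinear Schrödinger equation on the square torus, arXiv:2611.24906.

[CKSTT] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Transfer of energy to high frequencies in the cubic defocusing nonlinear Schrödinger equation, *Invent. Math.* 181 (2010).

[FKT] J. Feldman, H. Knörrer, E. Trubowitz, *Riemann Surfaces of Infinite Genus*, AMS, 2003.

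[GeK] P. Gérard, T. Kappeler, On the integrability of the Benjamin–Ono equation on the torus, *Comm. Pure Appl. Math.* 74 (2021).

[GK] B. Grébert, T. Kappeler, *The Defocusing NLS Equation and Its Normal Form*, EMS, 2014.

[Go] N. Godet, A lower bound on the blow-up rate for the Davey–Stewartson system on the torus, arXiv:1209.1017.

[GS] P. G. Grinevich, P. M. Santini, The finite-gap method and the periodic Cauchy problem for (2+1)-dimensional anomalous waves for the focusing Davey–Stewartson 2 equation, *Russian Math. Surveys* 77 (2022).

[Ka] T. Kato, *Perturbation Theory for Linear Operators*, Springer, 1966.

[KaP] T. Kappeler, J. Pöschel, *KdV & KAM*, Springer, 2003.

[KO] R. Kenyon, A. Okounkov, Planar dimers and Harnack curves, *Duke Math. J.* 131 (2006).

[KP] S. Kuksin, G. Perelman, Vey theorem in infinite dimensions and its application to KdV, *Discrete Contin. Dyn. Syst.* 27 (2010).

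[Kr] I. M. Krichever, Spectral theory of two-dimensional periodic operators and its applications, *Russian Math. Surveys* 44 (1989).

[KT] Y. Karshon, S. Tolman, The Gromov width of complex Grassmannians, *Algebr. Geom. Topol.* 5 (2005).

[Ma] A. Maspero, Tame majorant analyticity for the Birkhoff map of the defocusing nonlinear Schrödinger equation on the circle, *Nonlinearity* 31 (2018).

[Me] E. Meinrenken, Euler-like vector fields, normal forms, and isotropic embeddings, *Indag. Math.* 32 (2021).

[Mo] J.-C. Molnar, New estimates of the nonlinear Fourier transform for the defocusing NLS equation, *Int. Math. Res. Not.* (2015).

[MP] A. Maspero, M. Procesi, Long time stability of small finite gap solutions of the cubic nonlinear Schrödinger equation on $\mathbb T^2$, *J. Differential Equations* 265 (2018).

[MW] B. Muckenhoupt, R. Wheeden, Weighted norm inequalities for fractional integrals, *Trans. Amer. Math. Soc.* 192 (1974).

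[NRT] A. Nachman, I. Regev, D. Tataru, A nonlinear Plancherel theorem with applications to global well-posedness for the defocusing Davey–Stewartson equation and to the inverse boundary value problem of Calderón, *Invent. Math.* 220 (2020).

[Pe] P. Perry, Global well-posedness and long-time asymptotics for the defocussing Davey–Stewartson II equation in $H^{1,1}(\mathbb C)$, *J. Spectr. Theory* 6 (2016).

[RS] A. G. Reyman, M. A. Semenov-Tian-Shansky, Reduction of Hamiltonian systems, affine Lie algebras and Lax equations II, *Invent. Math.* 63 (1981).

[Ta] I. A. Taimanov, Two-dimensional Dirac operator and the theory of surfaces, *Russian Math. Surveys* 61 (2006).

[Tr] N. Trudinger, On imbeddings into Orlicz spaces and some applications, *J. Math. Mech.* 17 (1967).

[Wa] Y. Wang, Periodic cubic hyperbolic Schrödinger equation on $\mathbb T^2$, arXiv:1205.5205.
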